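# Global convergence of the rational QZ method

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic shift strategy under which the single shift rational QZ method converges on every Hessenberg pair. A deflation with backward error $\delta$ is reached after $O(\log(1/\delta))$ steps, with an absolute constant. The pair may be defective or singular, and it is not perturbed beforehand. If every shift is kept as a pole, the shifts and the deflation are determined by the last 44 rows of the pair. With a window that grows by one row per step the bound holds for arbitrary poles, and hence for the classical QZ and QR algorithms with early deflation. The proof rests on an identity between discrete Laplacians on the triangular lattice. We show that the logarithmic bound is optimal among methods based on shifted solves, and that it survives rounding errors. As a result, a generalized Schur form can be computed deterministically in $O(n^3\log(n/\delta))$ operations with $O(\log(n/\delta))$ bits of precision.

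## 1. Introduction.

This article concerns the number of iterations needed to bring a pair $A,B\in\mathbb C^{n\times n}$ to generalized Schur form. The standard tool is the QZ algorithm of Moler & Stewart [16]. Camps, Meerbergen & Vandebril [9], building on the pole manipulations of Berljafa & Güttel [6], extended it to the *rational QZ* (RQZ) method. This method acts on two Hessenberg matrices, and each step takes a new pole as well as a shift.

Their convergence theorem [9, Theorem 6.1] states that an RQZ step on a proper pair performs nested subspace iteration driven by rational functions, provided the shift and the poles avoid the eigenvalues. Camps, Mach, Vandebril & Watkins [8] refined this to individual pole swaps, and Steel, Camps, Meerbergen & Vandebril [19] treated multiple shifts. These results identify the mechanism of convergence. They do not supply shifts for which the method is guaranteed to converge.

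More is known for a single matrix. Wilkinson [21] proved global convergence of shifted QR for symmetric tridiagonal matrices. Banks, Garza-Vargas & Srivastava [3] treated diagonalizable Hessenberg matrices with a known bound $\kappa$ on the eigenvector condition number. They obtain a subdiagonal entry of relative size $\delta$ in $O(\log(1/\delta))$ iterations, each of degree $O(\log\kappa\log\log\kappa)$ and each involving trial steps. General matrices are first perturbed at random. In floating point this takes $O(n^3\log^2(n/\delta))$ operations and $O(\log^2(n/\delta))$ bits, up to $\log\log$ factors and calls to a small eigensolver [4, 5].

Amsel et al. [1, Problem 3.3] asked for a randomized algorithm of nearly cubic cost that needs only $O(\log(n/\delta))$ bits. Colbrook [11] recently gave one for the Schur form of a matrix, with $O(n^3\log^2(n/\delta))$ operations for a fixed failure probability. He also gave a deterministic diagonalization algorithm of nearly cubic cost in exact arithmetic [10]. Randomized divide-and-conquer methods run in nearly matrix multiplication time, for matrices [2] and for pencils [12], but the precision bound in [2] is $O(\log^4(n/\delta)\log n)$ bits.

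We strengthen the convergence theorem of [9] to an unconditional one with an explicit rate. Every Hessenberg pair deflates within $O(\log(1/\delta))$ single shift steps, and no step is tried and then discarded. For matrices this removes both the condition number and the random perturbation from [3]. For the Schur form it removes the randomness and one logarithmic factor from [11], and it covers all pencils. We do not match the exponent of $n$ in [2, 12], and unlike [10] we do not produce a well-conditioned eigenbasis.

Several ingredients have precedents. Our deflation is a form of aggressive early deflation [7, 15, 19]. Quadrature sums of the resolvent underlie contour integration methods [18], and Huang, Struthers, Sun & Zhang [14] use their norms to steer a recursive subdivision of the plane. Six shifts on a shrinking circle appear in [5], where high powers of the resolvent and a bound on $\kappa$ are needed. The new ingredient is an exact identity that relates one seven-point sum to twenty others, of which one is *coarser*. It guarantees progress in every round, however nonnormal the problem is.

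Section 2 describes the RQZ step and the deflation. The main theorem is stated and proved in Section 3. Section 4 contains lower bounds, Section 5 treats rounding errors, and Section 6 concludes.

Throughout, $x,y,g,v,w$ denote *row* vectors, $e_j$ is the $j$th column of the identity, and $\|\cdot\|$ is the Euclidean or spectral norm. A row vector has *depth at most $k$* if only its last $k$ entries can be nonzero; this is no condition if $k\ge n$. A point $\zeta\in\mathbb C\cup\{\infty\}$ is written as $\alpha/\beta$ with $|\alpha|^2+|\beta|^2=1$. For $\zeta=\infty$ we read $A-\zeta B$ as $B$. We put $\omega=e^{i\pi/3}$.

## 2. Hessenberg pairs, RQZ steps, and deflation.

A *Hessenberg pair* consists of two upper Hessenberg matrices. Its poles are the ratios $a_{j+1,j}/b_{j+1,j}$. We assume neither properness nor regularity.

### 2.1. The RQZ step.

Given a shift $\varrho=\alpha/\beta$, put
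$$C=\beta A-\alpha B,\qquad D=\bar\alpha A+\bar\beta B .$$
This change of variables is unitary and preserves the Hessenberg form. Below, $Q_j$ and $Z_j$ are rotations acting on rows, respectively columns, $j$ and $j+1$ of both matrices. A rotation is the identity if its target entry is already zero.

*Initialization.* Apply $Q_1^*$ to annihilate $c_{21}$. This makes $\varrho$ the first pole.

*Chasing.* For $j=2,\dots,n-1$, apply $Q_j^*$ to annihilate $c_{j+1,j}$. Since $c_{j,j-1}=0$ at this moment, the only fill-in is $d_{j+1,j-1}$. Apply $Z_{j-1}$ to annihilate it. Row $j+1$ of $C$ vanishes in columns $j-1$ and $j$, so it is unaffected. The pair is Hessenberg again, and the shift has moved down one position.

*Finalization.* To introduce a new pole $\xi$, apply $Z_{n-1}$ to annihilate the $(n,n-1)$ entry of $A-\xi B$. If $\xi=\varrho$, then $Z_{n-1}=I$ and we say that the shift is *kept*.

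This is the step of [9], with the swaps carried out directly as in [20], and it never breaks down. With all poles at infinity it is the QZ step [8]. We write $Q=Q_1\cdots Q_{n-1}$, $Z=Z_1\cdots Z_{n-1}$ and $(\hat A,\hat B)=Q^*(A,B)Z$.

When $Q_j$ is computed, column $j$ of $C$ has been changed by row rotations only. Therefore
$$R=Q^*C\ \text{ is upper triangular},\qquad \beta\hat A-\alpha\hat B=RZ. \tag{2.1}$$
The rows of $R$ can be read off during the step.

**Lemma 2.1.** *Let $k\le n$. An RQZ step has the following properties.*

I. *If $y$ has depth at most $k$, then $yQ$ and $yZ$ have depth at most $k+1$. If the shift is kept, then $e_n^TZ=e_n^T$.*

II. *Let $x$ have depth at most $k$. From the trailing $k\times k$ block of $R$ one obtains, in $O(k^2)$ operations, a vector $g$ of depth at most $k$ such that either $g(\hat A-\varrho\hat B)=xZ$, or $g\ne0$ and $g(\hat A-\varrho\hat B)=0$.*

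*Proof.* The matrices $Q$ and $Z$ are upper Hessenberg, and $Z_1,\dots,Z_{n-2}$ do not act on the last coordinate. This gives I. If the trailing block of $R$ is nonsingular, solve $gR=x$ by substitution and rescale $g$. Otherwise take a left null vector of the block, padded with zeros. In both cases II follows from (2.1). ∎

### 2.2. Early deflation.

**Definition 2.2.** A vector $y\neq0$ is a *$\delta$-null vector* of $(A,B)$ if $\|y(\beta A-\alpha B)\|\le\delta\|y\|$ for some $\alpha,\beta$ with $|\alpha|^2+|\beta|^2=1$.

The inequality $\|y(A-\zeta B)\|\le\delta\|y\|$ for some $\zeta$ is sufficient for this. A $\delta$-null vector of depth one means that the last rows of $A$ and $B$ are nearly dependent, which is the deflation criterion of [9]. Larger depths are handled in the usual way [7, 15].

**Lemma 2.3.** *Suppose we are given a $\delta$-null vector of depth at most $k\le n$ of a Hessenberg pair, together with its $\alpha,\beta$. Then $O(k^2n)$ operations give a unitary equivalence which, after perturbations of $A$ and $B$ of norm at most $\delta$, yields a Hessenberg pair with $a_{n,n-1}=b_{n,n-1}=0$.*

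*Proof.* Form $C$ and $D$ with these $\alpha,\beta$. Rotate the last $k$ rows so that the vector becomes a multiple of $e_n^T$. The last row of $C$ now has norm at most $\delta$, and we set it to zero. Rotate the last $\min(k+1,n)$ columns so that the last row of $D$ becomes a multiple of $e_n^T$.

The Hessenberg form can now fail only in the block with row and column indices $\max(n-k,1),\dots,n-1$. To the left of this block, only its first row can have nonzero entries. Triangularize the block of $D$ by column rotations, and then apply the Hessenberg, triangular reduction of [16] to the block. No row rotation in this process involves the first row of the block, so the Hessenberg form is restored. In total $O(k^2)$ rotations are used. ∎

## 3. Global convergence theorem.

**Theorem 3.1 (Global convergence).** *Let $(A,B)$ be any Hessenberg pair with $\|A\|,\|B\|\le1$, and let $0<\delta<1$. With the deterministic shifts of Section 3.2 the following statements hold.*

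I. *For every choice of the new poles, a $\delta$-null vector of the current pair is found after*
$$m\le 278\log_2(1/\delta)+149$$
*RQZ steps, and it has depth at most $m$. The strategy costs $O(\min(m,n)^2)$ operations per step.*

II. *If every shift is kept and seven shifts per round are repeated, a $\delta$-null vector of depth at most $44$ is found after at most*
$$343\log_2(1/\delta)+182$$
*RQZ steps. The strategy uses only the last $44$ rows and the rotations acting on them, and it costs $O(1)$ operations per step.*

In both cases Lemma 2.3 then deflates an eigenvalue with backward error $\delta$. The shifts do not depend on $\delta$; only the stopping tests do. We first derive the lattice identity, then describe the strategy, and finally prove the theorem.

### 3.1. An identity on the triangular lattice.

For $s\in\mathbb C$ and $r>0$, the *stencil* $(s,r)$ consists of the seven points $s$ and $s+r\omega^l$, $l=0,\dots,5$. For a vector-valued function $g$ on these points define
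$$\Delta g(s,r)=\sum_{l=0}^5 g(s+r\omega^l)-6g(s),\qquad \Phi(s,r)=\frac{\|\Delta g(s,r)\|}{r^4}.$$

The lattice $\mathbb Z[\omega]$ has $1,6,6,6,12,6$ points of squared modulus $0,1,3,4,7,9$, respectively. These are all of its $37$ points of modulus at most $3$. The *successors* of $(s,r)$ are the twenty stencils
$$(s,\,3r/2)\qquad\text{and}\qquad (s+\tau r/2,\;r/2),\quad \tau\in\mathbb Z[\omega],\ |\tau|\le2 .$$
The stencil $(s,r)$ and all its successors lie in the set
$$P(s,r)=\{s+\tau r/2:\ \tau\in\mathbb Z[\omega],\ |\tau|\le3\}.$$

**Lemma 3.2.** *For an arbitrary function $g$ from $P(s,r)$ to a normed space, some successor $(s',r')$ satisfies $\Phi(s',r')\ge\frac{16}{11}\Phi(s,r)$.*

*Proof.* Put $h=r/2$. Let $S_m$ be the sum of the translation operators by $h\tau$ over all $\tau\in\mathbb Z[\omega]$ with $|\tau|^2=m$. Then $\Delta g(\cdot,jh)=(S_{j^2}-6)g$ for $j=1,2,3$. Counting lattice neighbours gives
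$$S_1^2=6+2S_1+2S_3+S_4,\qquad S_1S_3=2S_1+2S_4+S_7,\qquad S_1S_4=S_1+2S_3+S_7+S_9 .$$
With $U=15+4S_1+S_3-S_4$ it follows that
$$US_1=24+24S_1+6S_3+6S_4-S_9 .$$
Subtracting $6U$ leaves $12S_4-S_9-66$. Hence
$$12\,(S_4-6)=(S_9-6)+(15+4S_1+S_3-S_4)(S_1-6). \tag{3.1}$$

The absolute values of the coefficients of the translations in $U$ add up to $15+24+6+6=51$. Apply (3.1) to $g$ at the point $s$, and let $\Phi_{\max}$ be the largest value of $\Phi$ on a successor. The triangle inequality gives
$$12\,(2h)^4\,\Phi(s,r)\le\big((3h)^4+51h^4\big)\Phi_{\max},$$
that is, $192\,\Phi(s,r)\le132\,\Phi_{\max}$. ∎

### 3.2. The shift strategy.

Fix a unit vector $x$. A *solve at $\zeta$* returns either a vector $g(\zeta)$ with
$$g(\zeta)(A-\zeta B)=x, \tag{3.2}$$
or a nonzero left null vector of $A-\zeta B$. We describe the strategy as a search in terms of solves. Each solve will be realized by one RQZ step with shift $\zeta$.

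*Stopping test.* If a solve returns a null vector, or a vector with $\|g(\zeta)\|\ge1/\delta$, return that vector and stop.

*Initialization.* Solve at $\infty$, at $0$, and at the six points $\omega^l$. If $\Phi(0,1)<3$, interchange the roles of $A$ and $B$. For the interchanged pair, $g(\infty)$ is a solution at $0$ and $-\omega^lg(\omega^l)$ is a solution at $\omega^{-l}$. Set $(s,r)=(0,1)$.

*Rounds.* While $\Phi(s,r)<12\delta^{-5}$, do the following. Solve at the $30$ points of $P(s,r)$ outside the stencil $(s,r)$. Replace $(s,r)$ by a successor with the largest $\Phi$, and retain only its seven vectors.

*Extraction.* Form
$$y_0=\Delta g(s,r),\qquad y_j=r^j\sum_{l=0}^5\omega^{jl}g(s+r\omega^l),\quad j=1,\dots,6 .$$
Return $y_j$ for the smallest $j\le5$ with $\|y_{j+1}\|\le\delta\|y_j\|$.

If $A-\zeta B$ is singular, a point that is revisited in a later round may receive a different solution. This is harmless, because each round uses one value per point.

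**Lemma 3.3.** *If $\|A\|,\|B\|\le1$, the search returns a $\delta$-null vector after at most $9.25\log_2(1/\delta)+4.7$ rounds.*

*Proof.* By (3.2), a vector returned by the stopping test is a $\delta$-null vector. So assume that $\|g(\zeta)\|<1/\delta$ for all solves.

Let $w$ and $\tilde w$ be the vectors $\Delta g(0,1)$ for the pairs $(A,B)$ and $(B,A)$:
$$w=\sum_l g(\omega^l)-6g(0),\qquad \tilde w=-\sum_l\omega^lg(\omega^l)-6g(\infty).$$
Then
$$wA+\tilde wB=\sum_l g(\omega^l)(A-\omega^lB)-12x=-6x. \tag{3.3}$$
Thus $\|w\|+\|\tilde w\|\ge6$, and the rounds start with $\Phi\ge3$. By Lemma 3.2 we have $\Phi\ge3(16/11)^t$ after $t$ rounds. The number of rounds is therefore at most
$$\left\lceil\frac{5\log_2(1/\delta)+2}{\log_2(16/11)}\right\rceil\le9.25\log_2(1/\delta)+4.7 .$$

When the rounds end, $\Phi(s,r)\ge12\delta^{-5}$ and $r^4\Phi(s,r)=\|y_0\|\le12/\delta$. Hence $r\le\delta$ and $y_0\neq0$. Since $\|y_6\|\le6r^6/\delta$, we obtain
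$$\frac{\|y_6\|}{\|y_0\|}\le\frac{6r^2}{\delta\,\Phi(s,r)}\le\frac{\delta^6}{2}. \tag{3.4}$$
So the index $j$ in the extraction exists. By its minimality, $\|y_j\|\ge\delta^j\|y_0\|>0$.

Write $g_l=g(s+r\omega^l)$. By (3.2) we have $g_l(A-sB)=x+r\omega^lg_lB$ and $g(s)(A-sB)=x$. Since $\sum_l\omega^{il}=0$ for $1\le i\le5$, it follows that
$$y_i(A-sB)=y_{i+1}B,\qquad i=0,\dots,5. \tag{3.5}$$
Therefore $\|y_j(A-sB)\|\le\|y_{j+1}\|\le\delta\|y_j\|$. ∎

### 3.3. Proof of the global convergence theorem.

Start with $x=e_n^T$. For each solve at $\zeta$, perform an RQZ step with shift $\zeta$, or with shift $1/\zeta$ if $A$ and $B$ were interchanged. Take the new vector from Lemma 2.1.II. Then replace $x$ by $xZ$ and every previously stored $g$ by $gQ$.

These updates preserve (3.2) and the norms of all linear combinations of the stored vectors. The iteration thus carries out the search of Section 3.2 in changing unitary coordinates, and Lemma 3.3 applies.

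For statement I, Lemma 2.1 shows by induction that after $m$ steps $x$ has depth at most $m+1$ and all stored vectors have depth at most $m$. The initialization takes $8$ steps and each round takes $30$. Lemma 3.3 now gives the bound on $m$. At most $37$ vectors are stored, so the cost of the strategy is dominated by the substitution in Lemma 2.1.II.

For statement II, we have $x=e_n^T$ throughout, so every solve returns a vector of depth one. Begin each round by repeating the solves at the seven points of the current stencil. If a new solution differs from the stored one, their difference is an exact null vector and we stop. Otherwise the stored vector again has depth one.

A round now takes $37$ steps. At its end all stored vectors have depth at most $37$. During the seven repetitions that open the next round their depth is at most $44$. The number of steps is at most $8+37\,(9.25\log_2(1/\delta)+4.7)$. ∎

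### 3.4. The Hessenberg QR algorithm.

Statement I includes the QR algorithm with early deflation: take $B=I$ and all poles at infinity. In [3] the goal is instead a small subdiagonal entry, and trial steps are allowed. In that setting we obtain shifts of bounded degree for all matrices.

**Corollary 3.4.** *Let $H$ be a Hessenberg matrix of order $n\ge8$ with $\|H\|\le1$, and let $0<\delta<1$. With $O(1+\log(1/\delta))$ single shift trial steps one finds a monic polynomial $p$ of degree $1$ or $7$ such that a QR step with $p$ produces a subdiagonal entry of modulus at most $\delta$.*

*Proof.* We may assume that no subdiagonal entry of $H$ is zero. Run the search on $(H,I)$ with $x=e_n^T$, solving by means of the factorizations $H-\zeta I=QR$. Here $r_{nn}=0$ if $\zeta$ is an eigenvalue, and $\|g(\zeta)\|=1/|r_{nn}|$ otherwise. The solve at $\infty$ returns $x$ and does not trigger the stopping test.

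For a stencil that contains no eigenvalue, put $p(z)=(z-s)((z-s)^6-r^6)$. Partial fractions give
$$\Delta g(s,r)\,p(H)=6r^6e_n^T. \tag{3.6}$$
Since $\|H^7-H\|\le2$, this shows that $\Phi(0,1)\ge3$, so no interchange takes place.

If the stopping test is triggered at $\zeta$, then $|r_{nn}|\le\delta$. The last row of $RQ$ has norm $|r_{nn}|$, so the polynomial $z-\zeta$ does the job.

Otherwise take $p$ for the final stencil, and let $p(H)=QR$ and $\hat H=Q^*HQ$. By (3.6) and $r\le\delta$,
$$\|e_n^Tp(\hat H)\|=|r_{nn}|=\frac{6r^2}{\Phi(s,r)}\le\frac{\delta^7}{2}.$$
Entry $n-7$ of $e_n^Tp(\hat H)$ is the product of the last seven subdiagonal entries of $\hat H$. One of these therefore has modulus less than $\delta$. ∎

## 4. Optimality.

Theorem 3.1 leaves two questions. Can fewer than logarithmically many steps suffice? Can one do without early deflation and trial steps?

### 4.1. The number of steps.

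A restriction is needed for the first question, since a method that inspects the whole pencil at no charge can take an eigenvalue as its shift.

A *solve-based method* is given a unit vector $x$. In each call it chooses a point $\alpha/\beta$ and a vector $v$ in the span of $x$ and of all vectors $yA$, $yB$ received earlier. It then receives a solution $y$ of $y(\beta A-\alpha B)=v$, together with $yA$ and $yB$. Its output must lie in the span of the solutions received.

The search of Section 3.2 is such a method. The model is also the natural one for shifts computed from the last $k$ rows of the pair. Indeed, if $C$ is nonsingular, then by (2.1) the last $k$ rows of $Q^*$ span the solutions of $yC=v$ with $v$ of depth at most $k$. The last $k-1$ coordinate vectors are already such solutions, so one step contributes one new solve.

**Theorem 4.1.** *Consider a deterministic solve-based method that makes $m$ calls, and let $n>m$. There is a regular pair of order $n$ with $\|A\|,\|B\|\le1$ for which the output is not a $\delta$-null vector for any $\delta<9^{-m}/4$.*

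*Proof.* We fix one row of the pair per call, in the manner of a resisting oracle [17]. Number the columns $0,\dots,n-1$ and take $x=e_0^T$. For $p=(\alpha,\beta)$, let $W_t(p)$ consist of the first $t$ rows of $2(\beta A-\alpha B)$. Put $\sigma_t=9^{-t}/2$. We maintain that $W_t(p)$ vanishes outside columns $0,\dots,t$, and that
$$\|yW_t(p)\|\ge\sigma_t\|y\|\qquad\text{for all }y\text{ and all unit vectors }p. \tag{4.1}$$
For $t=0$ there is nothing to check.

Suppose that call $t+1$ is made at $p_0$. Complete $p_0$ to an orthonormal basis $p_0,p_1$ of $\mathbb C^2$, and write $p=\gamma p_0+\theta p_1$. Choose a unit vector $w$, supported in columns $0,\dots,t$, that is orthogonal to the rows of $W_t(p_0)$. Define row $t+1$ as
$$\gamma\,\sigma_t\,w+\theta\,e_{t+1}^T ,$$
which is linear in $p$. The rows of $W_{t+1}(p_0)$ span all vectors supported in columns $0,\dots,t$. Every admissible $v$ is such a vector, so the call can be answered from the first $t+1$ rows.

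The terms $\theta e_{t+1}^T$ of different rows lie in different columns. For unit $p$ this gives $\|W_{t+1}(p)\|\le1+\sum_i\sigma_i<2$.

To verify (4.1) for $t+1$, let $(y,\mu)$ be a unit vector with last entry $\mu$, and put $\rho=\|(y,\mu)W_{t+1}(p)\|$. Then
$$\rho^2=\|yW_t(p)+\mu\gamma\sigma_tw\|^2+|\mu\theta|^2 .$$
If $|\theta|\le\sigma_t/4$, then $|\gamma|>0.99$. Using $W_t(p)=\gamma W_t(p_0)+\theta W_t(p_1)$ and the orthogonality of $w$, we get
$$\rho\ge|\gamma|\sigma_t-2|\theta|\ge\sigma_t/9 .$$
If $|\theta|>\sigma_t/4$, then $\sigma_t|\mu|\le4\rho$ and $\sigma_t\|y\|\le\rho+\sigma_t|\mu|\le5\rho$. Hence $\sigma_t\le\sigma_t(\|y\|+|\mu|)\le9\rho$. This proves (4.1) for $t+1$.

After $m$ calls, choose the remaining rows small and generic. Since $W_m(p)$ has full row rank, the pair is regular and nonsingular at all requested points, and $\|A\|,\|B\|\le1$. Our answers are then the only possible ones. All of them are supported in the first $m$ coordinates, so (4.1) with $t=m$ proves the claim. ∎

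A unitary equivalence brings this pair to Hessenberg form with $x=e_n^T$. Thus, within the model, no bound independent of $n$ improves on Theorem 3.1 by more than a constant factor. The theorem says nothing about deflations that occur elsewhere in the pencil.

### 4.2. The deflation criterion.

The second question has a negative answer for strategies that use a fixed window and bounded shifts.

**Proposition 4.2.** *Let $k<n$ and $\varepsilon>0$. Consider a deterministic rule that selects each QR shift in the closed unit disc, using only the trailing $k\times k$ blocks of the iterates so far. There is a Hessenberg matrix $H$ with $\|H\|\le1+\varepsilon$ whose subdiagonal entries all equal $\varepsilon$ during the first $n-k$ steps.*

*Proof.* Let $\Pi$ be the cyclic permutation with $\Pi e_j=e_{j+1}$ and $\Pi e_n=e_1$. Put $H=\operatorname{diag}(d_1,\dots,d_n)+\varepsilon\Pi$. The matrix $\Pi^*(H-d_1I)$ is upper triangular with diagonal entries $\varepsilon$. A QR step with shift $d_1$ therefore yields
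$$\Pi^*H\Pi=\operatorname{diag}(d_2,\dots,d_n,d_1)+\varepsilon\Pi .$$
Set $d_{n-k+1}=\dots=d_n=0$. After $t<n-k$ such steps, the blocks seen by the rule depend only on $d_1,\dots,d_t$. Define $d_{t+1}$ to be the next shift it selects. ∎

## 5. Rounding errors.

We use the standard model of floating point arithmetic with unit roundoff $u$, without overflow or underflow. Two standard facts are needed [13, Chapters 3, 8, and 19].

I. Computing $\ell$ rotations and applying them to a matrix or vector $M$, with the annihilated entries set to zero, gives the result of $\ell$ exactly unitary rotations up to an error $O(\ell u\|M\|_F)$. The passage between $(A,B)$ and $(C,D)$ is a transformation of the same kind.

II. Substitution with a triangular matrix $R$ of order $n$ gives the exact solution for a matrix $R+E$ with $|E|\le O(nu)|R|$.

The complete algorithm first reduces the pair to Hessenberg, triangular form by rotations. It then alternates the iteration of Theorem 3.1.I, with tolerance $\varepsilon=\delta/(8n)$, and the deflation of Lemma 2.3, always on the leading undeflated block. A zero on the diagonal of $R$ is replaced by $u$ before the substitution.

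**Theorem 5.1.** *There is an absolute constant $c$ with the following property. Let $n\ge2$, $0<\delta\le1/4$, and $u\le(\delta/n)^c$. For all $A,B\in\mathbb C^{n\times n}$ with $\|A\|,\|B\|\le1/2$, the algorithm ends after $O(n^3\log(n/\delta))$ operations. It returns upper triangular matrices $S,T$ such that*
$$\|Q^*AZ-S\|\le\delta,\qquad\|Q^*BZ-T\|\le\delta$$
*for some unitary $Q,Z$. The accumulated transformations are within $\delta$ of $Q$ and $Z$.*

*Proof.* Consider one search, and let $(A,B)$ now denote the pair on which it starts, with $\|A\|,\|B\|\le1$. Put
$$N=\left\lceil\frac{\log(7\varepsilon^{-5})}{\log(7/5)}\right\rceil .$$
During the first $N$ rounds we have $2^{-N}\le r\le(3/2)^N$, and all finite points visited have modulus at most $3(3/2)^N$. So $r$, $1/r$ and $|\zeta|$ are bounded by a fixed power of $1/\varepsilon$. A vector is stored only if its computed norm is less than $1/\varepsilon$.

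Refer all computed vectors to the starting coordinates by means of the exactly unitary rotations of fact I. Let $\zeta$ be the exact lattice point determined by the decisions taken, and let $g(\zeta)$ be the vector at the moment it is computed. There are $O(N)$ steps. By facts I and II there is an absolute constant $c_0$ such that the following hold with $\eta=(n/\varepsilon)^{c_0}u$.

(a) The current pair is within $\eta$ of the exact unitary transform of $(A,B)$.

(b) Every solve satisfies $\|g(\zeta)(A-\zeta B)-x\|\le\eta\,(1+\|g(\zeta)\|)$.

(c) Until the stopping test is triggered, $\|g(\zeta)\|\le1/\varepsilon+\eta$. The computed values of $\Phi$, $y_j$ and $\|y_j\|$ are within $\eta$ of the exact values formed from the vectors $g(\zeta)$. The identities (3.3) and (3.5) hold up to an error $\eta$.

Indeed, (a) and (b) are backward error statements. The quantities in (c) are linear combinations of at most seven stored vectors, or of their residuals, with coefficients bounded by a fixed power of $1/\varepsilon$. No error is multiplied by an inverse of $A-\zeta B$.

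Choose $c$ so large that $\eta\le\varepsilon^62^{-4N}/100$. This is possible because $N$ does not depend on $u$ and $2^{4N}$ is bounded by a fixed power of $1/\varepsilon$.

If the stopping test is triggered, (b) shows that the vector is a $2\varepsilon$-null vector. Suppose that it is not triggered. By (c) and (3.3), the rounds start with $\Phi\ge2$. Lemma 3.2 holds for arbitrary functions, and so for the inexact $g$. The selected successor therefore has a value of at least
$$\tfrac{16}{11}\Phi-2\eta\ge\tfrac75\Phi .$$
Consequently the rounds end after at most $N$ of them, with $\Phi\ge12\varepsilon^{-5}-\eta$.

The argument for (3.4) now gives $\|y_6\|\le0.6\,\varepsilon^6\|y_0\|$. Moreover $\|y_0\|=r^4\Phi\ge2\cdot2^{-4N}$, so $\eta\le\varepsilon^6\|y_0\|/200$. Hence the computed norms satisfy $\|y_6\|\le\varepsilon^6\|y_0\|$, and the extraction finds an index $j$. For this index $\|y_j\|\ge\varepsilon^5\|y_0\|/2$, so $\eta\le\varepsilon\|y_j\|/100$. By (c) and (3.5), $y_j$ is a $2\varepsilon$-null vector.

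In both cases the computed vector is a $3\varepsilon$-null vector of the current pair. Its depth is at most $\min(n,O(N))$, since the zero patterns in Lemma 2.1 are exact. The search and the deflation together thus cost $O(n^2N)$ operations and cause a backward error of at most $4\varepsilon$.

The initial reduction and the $n-1$ deflations contribute at most $4n\varepsilon=\delta/2$ in total. In particular, all norms remain below $1$, as was assumed. The claim on the accumulated transformations follows from fact I. ∎

For a single matrix, apply the theorem to $(A,I/2)$. Write $QSZ^*=A+E$ and $QTZ^*=I/2+F$. Then
$$Q\,S(2T)^{-1}Q^*=(A+E)(I+2F)^{-1}=A+O(\delta).$$
As $T$ is well conditioned, forming $S(2T)^{-1}$ gives a Schur form of $A$ within the same bounds on cost and precision.

## 6. Conclusion.

We have shown that the rational QZ method, with a suitable deterministic shift strategy and early deflation, converges on every Hessenberg pair at a universal linear rate. Keeping the shifts as poles confines the strategy to a window of fixed size. The logarithmic number of steps is optimal among solve-based methods, and it is retained in floating point with a logarithmic number of bits.

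The constants are worst-case bounds that we have not optimized, and we report no numerical experiments. The theorems concern the strategy of Section 3.2 and make no claim about Wilkinson shifts or poles. Since the search can start from any Hessenberg pair, it can be invoked whenever a faster heuristic fails to deflate within a prescribed number of steps.
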